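\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Almost normal crossings and maximal averages]
{Almost normal crossings and the sharp logarithmic condition
for maximal averages over $C^\infty$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p>2$, the $L^p$ boundedness of the maximal average over a
transversal $C^\infty$ surface in $\R^3$ is decided by the height of
the surface, unless $p$ equals the height. We prove a sharp theorem at
this endpoint for arbitrary $C^\infty$ surfaces. Let $D(\delta)$ be the
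largest area of a part of the surface lying within distance $\delta$ of
a plane. The maximal operator is bounded on $L^p$ if
$\delta^{-1/p}(\log 1/\delta)^{1/(p-1)}D(\delta)$ is integrable near $0$
with respect to $d\delta/\delta$. For every integer $p\ge3$, no smaller
power of the logarithm suffices. In particular, the integrability
condition of Iosevich and Sawyer, imposed uniformly over all planes, is
sufficient exactly when $p$ is not an integer. Both directions rest on
the almost normal crossings form of a $C^\infty$ function of two
variables.
\end{abstract}
\maketitle

\section{Introduction}

The object of this paper is the maximal operator
\begin{equation}
\M f(P):=\sup_{t>0}\Big|\int_S f(P-tX)\rho(X)\,d\sigma(X)\Big|,
\qquad P\in\R^3,
\end{equation}
where $S\subset\R^3$ is a $C^\infty$ surface with surface measure
$\sigma$ and $0\le\rho\in C_0^\infty(S)$. We always assume that $S$ is
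{\it transversal}: no affine tangent plane of $S$ contains the origin.
The question of which geometric properties of $S$ make $\M$ bounded on
$L^p$ goes back to Stein's work on spheres \cite{Ste76} and Bourgain's
work on circles \cite{Bou86}.

Let $d_H$ be the distance to a plane $H$. Iosevich and Sawyer
\cite{IS96} showed that $L^p$ boundedness forces $d_H^{-1/p}$ to be
integrable on $S$, and conjectured the converse for $p>2$. They proved
it for convex hypersurfaces of finite line type \cite{IS97}.
Ikromov, Kempe and M\"uller \cite{IKM10} proved it for all real analytic
surfaces in $\R^3$, and for $C^\infty$ surfaces when $p$ differs from the
height $h$ (see also \cite{Gre13}). They left the case $p=h$ open, and it
is still recorded as an exception in \cite{BLMW26}. In this case $\M$ is
unbounded if $S$ is analytic, but it can be bounded if $S$ is only
smooth. Thus the answer depends on flat functions, which Newton polygons
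do not detect.

Flat functions cause a similar difficulty for local zeta functions.
Using a factorization of Rychkov \cite{Ryc01}, Kamimoto \cite{Kam22}
showed that blowings up bring a non-flat $C^\infty$ function of two
variables to the {\it almost normal crossings} form
\begin{equation}\label{eq:anc}
u(x,y)\,x^a\big(y^m+\ve_1(x)y^{m-1}+\cdots+\ve_m(x)\big),
\end{equation}
with $u\neq0$ and flat $\ve_i$. He then separated a thin neighborhood of
$y=0$ from the rest and treated it by a van der Corput-type lemma.
We apply this idea to $\M$. At the endpoint, everything outside a thin
neighborhood of one branch of multiplicity $m=h$ turns out to be
harmless. Inside it, the flat coefficients determine how long the
surface stays close to a single plane.

Two further arguments lead to the sharp condition. First, parts of the
surface that follow different planes rarely contribute to $\M f$ at the
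same point and for the same $t$. Their contributions therefore add in
$\ell^p$. Secondly, this $\ell^p$ sum cannot be replaced by a supremum,
as the conjecture would suggest. If the flat coefficient is a staircase,
then $S$ has many parallel planes of high contact, and one function $f$
tests all of them. The two arguments give the same power $1/(p-1)$ of the
logarithm.

Section~2 states the problem and the main theorem. Section~3 contains
the geometric part. In Section~4 we isolate a model case and state the
two estimates from which sufficiency is deduced in Section~5. After the
lemmas of Section~6, these estimates are proved in Sections~7 and~8.
Section~9 constructs the example showing optimality, and Section~10 lists
what remains open.

\medskip
{\it Notation and symbols.}
\begin{itemize}
\item $A\lesssim B$ means $A\le CB$, and $A\sim B$ means
$A\lesssim B\lesssim A$. The positive constants $C,c$ may depend on
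$S,\rho,p$, but not on the running parameters.
\item $p'=p/(p-1)$, and $\xi=(\xi',\xi_3)\in\R^2\times\R$.
\item For a measure $\nu$, we write $\nu_t*f(P)=\int f(P-tX)\,d\nu(X)$.
\item Functions $F$ on an interval, depending on parameters, have
{\it order at most $d$} if each derivative of $F$ is bounded and
$\sum_{i=0}^d|F^{(i)}|\gtrsim1$, uniformly in the parameters.
\end{itemize}

\section{The endpoint problem and the main result}

\subsection{Newton data}
The boundedness of $\M$ is a local question on $S$ and is invariant
under linear changes of coordinates. Near a given point we may therefore
write
\begin{equation}\label{eq:graph}
S=\{(x,y,1+\phi(x,y))\},\qquad \phi(0,0)=0,\quad\nabla\phi(0,0)=0.
\end{equation}
Suppose that $\phi$ is not flat. Its Newton polygon is the convex hull of
the quadrants $(j,k)+\R_+^2$ for which $x^jy^k$ occurs in the Taylor
series. The boundary of the polygon meets the diagonal at a point
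$(d,d)$, and the smallest face containing this point is the
{\it principal face}. The {\it height} $h$ is the supremum of $d$ over
all smooth local coordinates. It is attained \cite{IM11}, and coordinates
attaining it are called {\it adapted}.

\subsection{Known results}
\begin{theorem}[\cite{IKM10}]\label{thm:IKM}
If $\phi$ is not flat and $\rho$ is supported sufficiently near
$(0,0,1)$, then $\M$ is bounded on $L^p(\R^3)$ for $p>\max\{h,2\}$.
\end{theorem}

\begin{theorem}[\cite{IS96}]
If $\M$ is bounded on $L^p$, then $\int_Sd_H^{-1/p}\rho\,d\sigma<\infty$
for every plane $H$ not containing the origin.
\end{theorem}

\subsection{Logarithmic conditions}
Fix a relatively compact open neighborhood $U\subset S$ of the support
of $\rho$, and put
$$D(\delta):=\sup_H\sigma(\{X\in U:d_H(X)\le\delta\}),$$
where $H$ runs over all planes. For $\beta\ge0$ consider the conditions
\begin{gather}
\sup_H\int_Ud_H^{-1/p}\log^\beta(2+1/d_H)\,d\sigma<\infty,
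\tag{$I_{p,\beta}$}\\
\int_0^{1/2}\delta^{-1/p}\log^\beta(1/\delta)\,D(\delta)\,
\frac{d\delta}{\delta}<\infty.\tag{$D_{p,\beta}$}
\end{gather}
By Fubini's theorem, $(I_{p,\beta})$ is equivalent to $(D_{p,\beta})$
with the supremum over $H$ moved outside the integral. Hence
$(D_{p,\beta})$ implies $(I_{p,\beta})$. The condition $(I_{p,0})$ is
the uniform version of the Iosevich--Sawyer condition.

\begin{problem}
Let $p>2$. Does $(I_{p,0})$ imply that $\M$ is bounded on $L^p$ for
every $C^\infty$ surface? If not, how much more integrability is needed?
\end{problem}

\subsection{Main theorem}
\begin{theorem}\label{thm:main}
Let $2<p<\infty$.
\begin{enumerate}
\item[(i)] If $p$ is not an integer, then $(I_{p,0})$ implies that $\M$
is bounded on $L^p(\R^3)$.
\item[(ii)] If $p$ is an integer, then $(D_{p,1/(p-1)})$ implies that
$\M$ is bounded on $L^p(\R^3)$. So does $(I_{p,\beta})$ for any
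$\beta>1/(p-1)$.
\item[(iii)] If $p$ is an integer, then there is a closed, star-shaped,
transversal $C^\infty$ surface $S$ such that, with $U=S$ and $\rho=1$,
the condition $(D_{p,\beta})$ holds for all $\beta<1/(p-1)$ and $\M$ is
unbounded on $L^p(\R^3)$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) For an integer $p\ge3$, the condition $(D_{p,\beta})$ is thus
sufficient for all surfaces if and only if $\beta\ge1/(p-1)$.

(2) Part (i) follows quickly from Theorem~\ref{thm:IKM}. The new
assertions are (ii) and (iii).

(3) Part (ii) assumes no convexity of $S$ and no monotonicity of the flat
terms, which may oscillate infinitely often.
\end{remark}

\section{Almost normal crossings along the principal branch}

\subsection{The principal branch}
The first lemma is close to the integrability results in \cite{Gre06}
and \cite{IKM10}.

\begin{lemma}\label{lem:branch}
Let $p>2$, and suppose that $|\phi|^{-1/p}$ is integrable near the
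origin. Then $\phi$ is not flat, and either $h<p$ or the following holds.
The number $p=h=:m$ is an integer, and after a rotation of the
$(x,y)$-plane there is a $C^\infty$ function $\psi$ with
$\psi(0)=\psi'(0)=0$ such that
$$\Phi(x,w):=\phi(x,\psi(x)+w)$$
has Taylor series $w^mG(x,w)$. Here $G(x,0)=c_*x^a+\cdots$ with
$c_*\ne0$ and $0\le a<m$.
\end{lemma}

\begin{proof}
Clearly $\phi$ is not flat. Suppose that $h\ge p$, and take adapted
coordinates $(u,v)$. If the principal face is compact, there are
$k_1,k_2>0$ with $k_1+k_2=1/h$ such that $|\phi|\lesssim r$ on
$\{|u|\le r^{k_1},|v|\le r^{k_2}\}$. The integral of $|\phi|^{-1/p}$ over
this set is $\gtrsim r^{1/h-1/p}$. It does not tend to $0$ with $r$,
which is a contradiction.

So the principal face is unbounded. After exchanging $u$ and $v$ if
necessary, the Taylor series is $v^m\tilde G(u,v)$, where $m=h$ and
$\tilde G(u,0)$ has order $a<m$. The integral over
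$\{|u|\le r,|v|\le r^k\}$ is $\gtrsim r^{1+k-km/p}$ for each $k$, so
$m=p$. Rotate so that the curve $v=0$ becomes $y=\psi(x)$ with
$\psi'(0)=0$. Then $v$ is a unit times $y-\psi(x)$, and on the curve $u$
is a unit times $x$. This gives the assertion.
\end{proof}

In Sections 3, 4, 7 and 8 we assume that the second alternative holds,
so that $p=m\ge3$. In the notation of \cite{Kam22}, we then have
$\mu_0(\phi)=\delta_0(\phi)=m$.

\subsection{Blowings up}
We need only the charts of the almost resolution that contain this
branch, and we construct them directly. Give $x,w$ the weights $1,e$,
where $e$ is a positive integer. Let $G_e$ be the part of $G$ of lowest
weighted degree, and let $a_e\le a$ be this degree. After $e$ blowings
up, Taylor's formula in $x$ gives
\begin{equation}\label{eq:blow}
\Phi(x,x^ew)=x^{em+a_e}\Phi_e(x,w),\qquad \Phi_e(0,w)=w^mG_e(1,w),
\end{equation}
with $\Phi_e$ smooth near $\{0\}\times\R$.

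Put $N:=a+3$, so that $\Phi_N(0,w)=c_*w^m$. By the implicit function
theorem, $\partial_w^{m-1}\Phi_N=0$ has a smooth solution $w(x)$ with
$w(0)=0$. It is flat because $\partial_w^{m-1}\Phi_N(x,0)$ is flat.
Replace $\psi$ by $\psi+x^Nw(x)$. This does not change $G$, and now
$\partial_w^{m-1}\Phi(x,0)\equiv0$. Hence
\begin{equation}\label{eq:normal}
\Phi(x,w)=\sum_{i=0}^{m-2}\ve_i(x)w^i+\Psi(x,w)w^m,
\end{equation}
where the $\ve_i$ are flat, $\Psi$ is smooth and
$\Psi(x,0)=c_*x^a+O(x^{a+1})$. In the chart $e=N$, this is the version of
\eqref{eq:anc} that we use. For $x\ne0$ put
$$\gamma(x):=\max_{2\le i\le m-2}|\ve_i(x)/x^a|^{1/(m-i)},$$
with $\gamma=0$ if $m=3$. Then $\gamma(x)=O(|x|^k)$ for every $k$.

\subsection{Orders of vanishing}
With respect to the weights $1,2$, the lowest part of the Taylor series
of $\phi$ is
$$\phi_2(x,y)=(y-b_0x^2)^mG_2(x,y-b_0x^2),\qquad b_0=\psi''(0)/2.$$

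\begin{lemma}\label{lem:outer}
At each point with $y\ne b_0x^2$, some partial derivative of $\phi_2$ of
order between $2$ and $m-1$ is nonzero.
\end{lemma}

\begin{proof}
Suppose not. Euler's identity, applied to the first derivatives of
$\phi_2$ and then to $\phi_2$, shows that $\phi_2$ vanishes to order at
least $m$ at the point. Then $G_2$ has a zero of order at least $m$. But
$G_2$ is a nonzero polynomial of degree at most $a_2<m$.
\end{proof}

\begin{lemma}\label{lem:slices}
There are $c_0,C_0>0$ such that the following hold for small $x\ne0$ and
$R>0$. Write $F(v)=\delta^{-1}\partial_v^2[\Phi(x,Rv)]$.
\begin{enumerate}
\item[(i)] If $|x|^N/2\le R\le c_0x^2$, then for some
$\delta\gtrsim|x|^aR^m$ the function $F$ has order at most $m-3$ on
$1/4\le|v|\le4$.
\item[(ii)] If $C_0\gamma(x)\le R\le|x|^N$ and $\delta=|x|^aR^m$, then
$F$ has order $0$ on $1/4\le|v|\le4$, and
$|\Phi(x,w)-\ve_0(x)-\ve_1(x)w|\lesssim\delta$ for $|w|\le4R$.
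\item[(iii)] If $C_0\gamma(x)/2\le R\le C_0\gamma(x)$ and
$\delta=|x|^aR^m$, then $F$ has order at most $m-3$ on $|v|\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $d$ be the order of vanishing of $G_2(1,w)$ at $w=0$. If $d>0$,
then $x^a$ does not occur in $G_2$, so $2d\le a_2\le a-1\le m-2$. In all
cases $d\le m-3$.

Put $B=m+d$, $\lambda_i=\partial_w^i\Phi(x,0)/i!$ and
$\delta=\max_{m\le i\le B}|\lambda_i|R^i$. Then
$\delta\gtrsim|x|^aR^m$. By \eqref{eq:blow} with $e=2$,
$$|\lambda_B|\sim|x|^{a_2+2m-2B},\qquad
|\partial_w^i\Phi(x,w)|\lesssim_i|x|^{a_2+2m-2i}\quad(|w|\le4x^2).$$
Thus the derivatives of $\Phi(x,Rv)$ of order $i>B$ are $O_i(c_0\delta)$.
The flat coefficients $\lambda_i$, $i<m$, are $o(\delta)$ as $x\to0$.
So $F$ is bounded in $C^\infty$, and it differs from $v^{m-2}q(v)$ by
$O(c_0)+o(1)$ in $C^d$. Here $q$ is a polynomial of degree at most $d$
whose largest coefficient has size $\sim1$. Away from $v=0$, the zeros of
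such a product have multiplicity at most $d$. The claim follows by
compactness if $c_0$ is small.

(ii), (iii) By \eqref{eq:normal}, in $C^\infty([-4,4])$ we have
$$\delta^{-1}\big(\Phi(x,Rv)-\ve_0-\ve_1Rv\big)
=\pm c_*v^m+\sum_{i=2}^{m-2}e_iv^i+o(1),$$
where $\max|e_i|^{1/(m-i)}=\gamma(x)/R$. This gives (ii) if $C_0$ is
large. In (iii), the second derivative of this polynomial has degree
$m-2$, has no term $v^{m-3}$, and has a lower coefficient of size
$\sim1$. It therefore has no zero of multiplicity $m-2$, and compactness
applies again.
\end{proof}

\section{Maximal averages in the model case}

We work in a neighborhood of $(0,0,1)$ in $U$ so small that Section~3
applies, $|X-(0,0,1)|\le1/10$ and $|\nabla\phi|\le1/10$. We assume that
$\rho$ is supported in a smaller neighborhood, where $|x|,|y|<x_0$.
Absorbing the Jacobian in $\rho$, we write $\mu=\rho\,dxdy$ for the
measure on $S$ that defines $\M$.

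\subsection{Decomposition in frequency}
Let
$$\Omega_l=\{\xi:2^{l-1}\le|\xi_3|\le2^{l+1},\ |\xi'|\le|\xi_3|\}.$$
Choose smooth multipliers $\pi_l(\xi)=\pi_0(2^{-l}\xi)$ supported in
$\Omega_l$ with $\sum_{l\in\Z}\pi_l=1$ for $|\xi'|<|\xi_3|/2$. Let
$\Pi_l$ be the corresponding operators. For a measure $\nu$ and $n\ge1$
put
$$\M_n[\nu]f:=\sup_{k\in\Z}\ \sup_{2^{-k}\le t\le2^{1-k}}
|\nu_t*\Pi_{k+n}f|.$$
The function $\hat\mu$ and its derivatives decrease rapidly for
$|\xi'|\ge|\xi_3|/2$. Hence
$\hat\mu(t\xi)(1-\sum_{n\ge1}\pi_n(\xi))$ is a Schwartz function,
uniformly for $1\le t\le2$. It follows that
\begin{equation}\label{eq:HL}
\M f\lesssim M_{HL}f+\sum_{n\ge1}\M_n[\mu]f,
\end{equation}
where $M_{HL}$ is the Hardy--Littlewood maximal operator.

Write $\|u\|_*=\|\sup_{1\le t\le2}|u(\cdot,t)|\|_p$. Let $N_n(\nu)$ be
the best constant in $\|\nu_t*f\|_*\le N_n(\nu)\|f\|_p$ for $\hat f$
supported in $\Omega_n$. Interpolation between $L^2$ and $L^\infty$ gives
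$\sum_l\|\Pi_lf\|_p^p\lesssim\|f\|_p^p$. Replacing the supremum in $k$ by
an $\ell^p$ sum and rescaling, we get
\begin{equation}\label{eq:global}
\|\M_n[\nu]f\|_p\lesssim N_n(\nu)\|f\|_p.
\end{equation}

\subsection{Decomposition of the measure}
Put
\begin{gather*}
X(x,w)=(x,\psi(x)+w,1+\Phi(x,w)),\\
\Gamma(x)=X(x,0),\qquad V(x)=(0,1,\ve_1(x)).
\end{gather*}
Thus $\Gamma'(x)$ and $V(x)$ span the tangent plane at $\Gamma(x)$.
For $j\ge1$ let
\begin{gather*}
R_j(x)=(2^{-j}|x|^{-a})^{1/m},\\
A_j=\{0<|x|<x_0:\ C_0\gamma(x)\le R_j(x)\le|x|^N\}.
\end{gather*}
Let $d\omega=|x|^{-a/m}dx$ on $(-x_0,x_0)$. Since $a\le m-1$, we have
$\omega(E)\lesssim|E|^{1/m}$.

Fix an even $\chi\in C_0^\infty(-2,2)$ that equals $1$ on $[-1,1]$ and is
nonincreasing on $\R_+$. For $x\in A_j$ define a positive measure of mass
$O(1)$ by
$$\int f\,d\nu_{x,j}=\frac1{R_j}\int f(X(x,w))
\big[\chi(w/R_j)-\chi(w/R_{j+1})\big]\rho\,dw.$$
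Finally put
$$\mu_j:=2^{-j/m}\int_{A_j}\nu_{x,j}\,d\omega(x),\qquad
\mu^0:=\mu-\sum_{j\ge1}\mu_j.$$
Note that $0\le\mu_j\le\mu$, since $2^{-j/m}d\omega=R_j\,dx$.

\begin{proposition}\label{prop:rest}
$\sum_{n\ge1}N_n(\mu^0)<\infty$.
\end{proposition}

The measures $\mu_j$ form the model case. Let
$\mathcal Z=\{\zeta\in\R^3:1/2\le|\zeta|\le2\}$ and
\begin{equation}\label{eq:L}
L_j:=\sup_{\zeta\in\mathcal Z}\omega\big(\{x\in A_j:
|\zeta\cdot\Gamma(x)-1|+|\zeta\cdot V(x)|\le2^{-j/7}\}\big).
\end{equation}
This number measures how much of $\mu_j$ can follow one plane. The main
analytic estimate is the following.

\begin{theorem}\label{thm:model}
If $\sum_jj^{1/(p-1)}L_j<\infty$, then
$$\sum_{j,n\ge1}\|\M_n[\mu_j]f\|_p\lesssim\|f\|_p.$$
\end{theorem}

\section{Proof of Theorem~\ref{thm:main} (i) and (ii)}

By a partition of unity we may work near one point, in the form
\eqref{eq:graph}. Each hypothesis, applied to the tangent plane, shows
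that $|\phi|^{-1/p}$ is locally integrable. If $h<p$, we use
Theorem~\ref{thm:IKM}. By Lemma~\ref{lem:branch}, this proves (i) and
reduces (ii) to the situation of Section~4. By \eqref{eq:HL},
\eqref{eq:global} and Proposition~\ref{prop:rest}, it remains to verify
the hypothesis of Theorem~\ref{thm:model}.

Let $j$ be large and $\zeta\in\mathcal Z$. Let $E$ be the set in
\eqref{eq:L}, and let $H=\{\zeta\cdot X=1\}$. Put
$E'=\{x\in E:|x|^{a+mN}\ge2^{-j/14}\}$, so that
$\omega(E\setminus E')\lesssim2^{-cj}$.

Take $x\in E'$ and $2^{-j/7}\le s\le2^{-j/14}$. Then
$R=(s|x|^{-a})^{1/m}$ satisfies $C_0\gamma(x)\le R\le|x|^N$. By
Lemma~\ref{lem:slices}~(ii), we have $d_H(X(x,w))\le Cs$ for $|w|\le R$.
Integration in $x$ gives
\begin{equation}\label{eq:lower}
\sigma(\{X\in U:d_H\le Cs\})\gtrsim s^{1/p}\omega(E'),\qquad
2^{-j/7}\le s\le2^{-j/14}.
\end{equation}
The choice $s=2^{-j/7}$ yields
$L_j\lesssim2^{-cj}+2^{j/(7p)}D(C2^{-j/7})$. Since $D$ is monotone,
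$(D_{p,1/(p-1)})$ implies $\sum j^{1/(p-1)}L_j<\infty$.

Under $(I_{p,\beta})$, integrate \eqref{eq:lower} against
$s^{-1/p}\log^\beta(1/s)\,ds/s$ over the whole range of $s$. This gives
$j^{1+\beta}\omega(E')\lesssim1$. Hence $L_j\lesssim j^{-1-\beta}$, and
the same series converges if $\beta>1/(p-1)$. \qed

\section{Auxiliary lemmas}

\subsection{Two known estimates}
\begin{lemma}[van der Corput; see \cite{CCW99}]\label{lem:vdc}
If $k\ge1$ and $|F^{(k)}|\ge A$ on an interval, then the subset where
$|F|\le\delta$ has measure at most $C_k(\delta/A)^{1/k}$.
\end{lemma}

The next lemma is the local smoothing estimate of Mockenhaupt, Seeger and
Sogge \cite{MSS93} for averages over plane curves. It is applied to
families of curves in \cite{Ios94} and \cite{IKM10}.

\begin{lemma}\label{lem:MSS}
For $2<p<\infty$ there is $\eta\in(0,1/p]$ with the following property.
Let $g$ be smooth with $|g''|\ge c$ on a compact interval $I$, and let
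$b\in C_0^\infty(I)$. If $\lambda\ge1$ and $\hat f$ vanishes for
$|\xi|<\lambda$, then
$$\Big\|\int f(y-t(v,g(v)))b(v)\,dv\Big\|_{L^p(\R^2\times[1,2])}
\le C\lambda^{-1/p-\eta}\|f\|_{L^p(\R^2)}.$$
For fixed $c$, the constant $C$ is uniform when $g$ and $b$ range over
bounded subsets of $C^\infty(I)$.
\end{lemma}

We also use the elementary inequality
\begin{equation}\label{eq:sob}
\sup_{[1,2]}|u|^q\lesssim2^n\int_1^2\big(|u|^q+|2^{-n}u'|^q\big)\,dt,
\qquad q\ge1,\ n\ge0.
\end{equation}

\subsection{Curves in vertical planes}
The following is a version of the rescaling argument of \cite{Ios94}.

\begin{lemma}\label{lem:curve}
Let $Y(v)=(y_0+ve,k(v))$, where $y_0,e\in\R^2$, $e\ne0$, and $v$ lies in
an interval $I$ of length $\sim1$. Suppose that $Y$ and $Y'$ are bounded
and that $k''=\delta F$, where $0<\delta\lesssim1$ and $F$ has order at
most $d$. Let $\nu$ be the image of $b(v)\,dv$ under $Y$, where $b$ is
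bounded in $C^\infty$ and supported at distance $\gtrsim1$ from the ends
of $I$.
\begin{enumerate}
\item[(i)] If $d=0$, then
$N_n(\nu)\lesssim\delta^{-1/p}\min\{2^n\delta,(2^n\delta)^{-1}\}^\eta$.
\item[(ii)] If $d+2<p$, then $\sum_nN_n(\nu)\lesssim\delta^{-1/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Assume $0\in I$ and write $Y(v)=Y(0)+vY'(0)+g(v)\,\delta e_3$, where
$e_3=(0,0,1)$ and $g''=F$. Translation by $tY(0)$ does not change the
norm in $L^p(\R^3\times[1,2])$. Take a basis of $\R^3$ whose first two
vectors are $Y'(0)$ and $\delta e_3$. In this basis the operator is that
of Lemma~\ref{lem:MSS} in the first two variables, and on $\Omega_n$ the
second frequency variable has size $\sim\lambda:=2^n\delta$. Therefore
$$\|\nu_t*f\|_{L^p(\R^3\times[1,2])}\lesssim
\min\{1,\lambda^{-1/p-\eta}\}\|f\|_p$$
if $\hat f$ is supported in $\Omega_n$. Since
$\partial_t(\nu_t*f)=-\sum_i(X_i\nu)_t*\partial_if$, the same bound holds
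for $2^{-n}\partial_t(\nu_t*f)$. Now apply \eqref{eq:sob}.

(ii) After a finite partition of unity, and lowering $d$ if necessary,
we may assume that $|F^{(d)}|\sim1$. The set $Z$ of zeros of
$F,\dots,F^{(d-1)}$ has at most $d^2$ points. Take a Whitney partition of
unity on $\operatorname{supp}b\setminus Z$, adapted to intervals $J$ with
$2^{d+1}J\subset I\setminus Z$, with $O(1)$ intervals of each dyadic
length.

Suppose that a function $u$ has no zero on $2J'$ and that $|u'|\sim A$
there. Then on $J'$ we have $|u|\gtrsim A|J'|$, so $|u|$ is comparable to
a constant on $J'$. Apply this successively to $F^{(d-1)},\dots,F$. On
$2J$ we obtain
$$|F|\sim F_J\gtrsim|J|^d,\qquad |F^{(i)}|\lesssim|J|^{-i}F_J$$
for a constant $F_J$ and all $i\le d$. The last bound also holds for
$i>d$, because $|F^{(i)}|\lesssim1$. Rescale $J$ to unit length and apply
(i) with $\delta|J|^2F_J$ in place of $\delta$. This gives
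$$\sum_nN_n(\nu)\lesssim\delta^{-1/p}\sum_J|J|^{1-(d+2)/p}
\lesssim\delta^{-1/p}.\qedhere$$
\end{proof}

\section{Proof of Proposition~\ref{prop:rest}}

For $x\ne0$, let $j_0$ be the least $j$ with $R_j\le|x|^N$, and let $j_1$
be the least $j$ with $R_j<C_0\gamma(x)$. With $w=y-\psi(x)$, the density
of $\mu^0$ with respect to $\mu$ is
$$\Big[1-\chi\Big(\frac w{c_0x^2}\Big)\Big]
+\Big[\chi\Big(\frac w{c_0x^2}\Big)-\chi\Big(\frac w{R_{j_0}}\Big)\Big]
+\chi\Big(\frac w{R_{j_1}}\Big).$$
The last term is absent when $\gamma(x)=0$. We slice each term into
curves and use Lemma~\ref{lem:curve}~(ii) with $d=m-3$, together with
Minkowski's inequality.

Decompose the first term dyadically with respect to the dilations
$(x,y)\mapsto(rx,r^2y)$. On a fixed annulus,
$$\phi(rx,r^2y)=r^{2m+a_2}(\phi_2(x,y)+O(r))\quad\text{in }C^\infty.$$
For small $r$ the rescaled densities are bounded in $C^\infty$ and are
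supported in a fixed compact set disjoint from $y=b_0x^2$. By
Lemma~\ref{lem:outer} this set is covered by finitely many discs, on each
of which $|\partial_e^i\phi_2|\gtrsim1$ for some direction $e$ and some
$2\le i\le m-1$. Slice along the lines parallel to $e$, which are also
lines in the original coordinates. The piece at scale $r$ contributes
$O(r^3r^{-(2m+a_2)/m})=O(r^{1-a_2/m})$. This is summable over dyadic $r$.

For the other two terms, fix $x$. The second is a sum of
$O(\log(1/|x|))$ differences $\chi(w/R)-\chi(w/R')$, with
$R/2\le R'\le R$ and $R$ as in Lemma~\ref{lem:slices}~(i). The third is
covered by Lemma~\ref{lem:slices}~(iii). Each piece contributes
$O(R\delta^{-1/m})=O(|x|^{-a/m})$. Since $|x|^{-a/m}\log(1/|x|)$ is
integrable, the proposition follows. \qed

\section{Proof of Theorem~\ref{thm:model}}

By Lemma~\ref{lem:slices}~(ii) and Lemma~\ref{lem:curve}~(i),
\begin{equation}\label{eq:arc}
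N_n(\nu_{x,j})\lesssim2^{j/p}2^{-\eta|n-j|},\qquad
N_n(\mu_j)\lesssim2^{-\eta|n-j|}.
\end{equation}
Put $\kappa=1/(300p)$. By \eqref{eq:arc} and \eqref{eq:global}, it
suffices to sum over large $j$ and $|n-j|\le\kappa j/2$. Fix such $j,n$,
and write
$$\delta=2^{-j},\quad \tau=\delta^{1-3\kappa},\quad \nu_x=\nu_{x,j},
\quad W(P)=(1+|P|)^{-4}.$$
Until Section~8.5 we take $1\le t\le2$.

\subsection{A decomposition of the average}
For $\zeta\in\mathcal Z$ let
$$E(\zeta)=\{x\in A_j:|\zeta\cdot\Gamma(x)-1|
+R_j(x)|\zeta\cdot V(x)|\le\tau\}.$$
On the support of $\nu_x$ we have
\begin{equation}\label{eq:line}
X(x,w)=\Gamma(x)+wV(x)+O(\delta),\qquad|w|\le2R_j(x).
\end{equation}
Since $R_j\ge\delta^{1/3}$, we also have
\begin{equation}\label{eq:V}
|\zeta\cdot V(x)|\le\delta^{1/2}\qquad\text{for }x\in E(\zeta).
\end{equation}
Choose $\zeta_1,\zeta_2,\ldots\in\mathcal Z$ successively, for as long as
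possible, so that $E_i=E(\zeta_i)\setminus(E_1\cup\dots\cup E_{i-1})$ has
$\omega(E_i)\ge\delta^\kappa$. There are $O(\delta^{-\kappa})$ such sets.
The remainder $E_0\subset A_j$ satisfies
$\omega(E_0\cap E(\zeta))<\delta^\kappa$ for all $\zeta\in\mathcal Z$.

Next put $\alpha_x(\xi)=\xi'/\xi_3+\nabla\phi(x,\psi(x))$. This vanishes
when $\xi$ is normal to $S$ at $\Gamma(x)$. For $0<s\le1$, let
$Q^s_{x,l}$ be the operator with multiplier
$\pi_l(\xi)\chi(|\alpha_x(\xi)|/s)$. After a bounded shear, this is a
bump function adapted to a box with sides $2^ls,2^ls,2^l$. Its kernel $K$
therefore satisfies, for every $M$,
\begin{equation}\label{eq:kernel}
\|K\|_1\lesssim1,\qquad|K(P)|\lesssim_M2^{3l}s^2(1+2^ls|P|)^{-M}.
\end{equation}
With $Q_x=Q^{\delta^\kappa}_{x,n}$, define $u_0$ and $u_i$ by
$$\delta^{-1/p}(\mu_j)_t*\Pi_nf=u_0+\sum_{i\ge1}u_i,\qquad
u_i=\int_{E_i}(\nu_x)_t*Q_xf\,d\omega(x)\quad(i\ge1).$$

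Divide $\R^3$ into a grid of cubes $q$ of side $\delta^{1/6}$. Let $u^q$
be the sum of the $u_i$ with $\zeta_i\in q$, and let $E^q$ be the union
of the corresponding $E_i$. In the manner of Bourgain and Guth
\cite{BG11}, we have the pointwise bound
\begin{equation}\label{eq:broad}
\Big|\sum_{i\ge1}u_i\Big|\le27\max_q|u^q|
+\sum_{|\zeta_i-\zeta_{i'}|\ge\delta^{1/6}}\min\{|u_i|,|u_{i'}|\}.
\end{equation}
Indeed, let $q^*$ attain the maximum. If $q$ does not touch $q^*$, then
$|u^q|=\min\{|u^q|,|u^{q^*}|\}$, and this is at most the sum of the
minima over $\zeta_i\in q$, $\zeta_{i'}\in q^*$.

\subsection{The term $u_0$}
\begin{lemma}\label{lem:u0}
$\delta^{1/p}\|u_0\|_*\lesssim\delta^{\kappa/(2p)}\|f\|_p$.
\end{lemma}

\begin{proof}
The multiplier of $u_0$ is $\pi_n(\xi)\hat\lambda_\xi(t\xi)$, where
$\lambda_\xi=\int_{A_j}b(x,\xi)\nu_x\,d\omega(x)$. Here $b=1$ on $E_0$,
and $b=1-\chi(\delta^{-\kappa}|\alpha_x(\xi)|)$ elsewhere. Fix
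$\xi\in\Omega_n$ and let $\zeta\in\mathcal Z$ be parallel to $\xi$. We
claim that
\begin{equation}\label{eq:slab}
\lambda_\xi(\{X:|\zeta\cdot X-1|\le\delta^{1-\kappa}\})
\lesssim\delta^\kappa.
\end{equation}

If $x\notin E(\zeta)$, then by \eqref{eq:line} this slab has
$\nu_x$-measure $O(\delta^{1-\kappa}/\tau)=O(\delta^{2\kappa})$. The set
$E_0\cap E(\zeta)$ contributes $O(\delta^\kappa)$. For the remaining $x$
with $b\ne0$, we have $x\in E(\zeta)$ and
$$|\zeta\cdot\Gamma'(x)|+|\zeta\cdot V(x)|\sim|\alpha_x(\xi)|
\ge\delta^\kappa.$$
By \eqref{eq:V}, such $x$ satisfy
$|\zeta\cdot\Gamma'|\gtrsim\delta^\kappa$ and
$|\zeta\cdot\Gamma-1|\le\tau$. Since $\Gamma''$ is bounded, they occupy
length $O(\tau\delta^{-\kappa})$ in each interval of length
$c\delta^\kappa$. Their $\omega$-measure is thus
$O((\tau\delta^{-2\kappa})^{1/m})=O(\delta^\kappa)$. This proves
\eqref{eq:slab}.

Majorizing the indicator function of $[1,2]$ by a smooth bump, we obtain
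$$\int_1^2|\hat\lambda_\xi(t\xi)|^2dt\lesssim
\iint\frac{d\lambda_\xi(X)\,d\lambda_\xi(Y)}{(1+|\xi\cdot(X-Y)|)^2}.$$
For fixed $Y$, the vector $\zeta=\xi/(\xi\cdot Y)$ lies in $\mathcal Z$,
and $|\xi\cdot(X-Y)|\sim2^n|\zeta\cdot X-1|$. Outside the slab in
\eqref{eq:slab} this is $\gtrsim\delta^{-\kappa/2}$. So the double
integral is $O(\delta^\kappa)$. The same bound holds for
$2^{-n}\partial_t\hat\lambda_\xi(t\xi)$, where the measure only acquires
a bounded factor.

By \eqref{eq:sob} and Plancherel's theorem, $f\mapsto\sup_t|u_0|$ has
norm $O(2^{n/2}\delta^{\kappa/2})$ on $L^2$. By \eqref{eq:kernel} it has
norm $O(1)$ on $L^\infty$. Its norm on $L^p$ is therefore
$O(2^{n/p}\delta^{\kappa/p})$, and $2^n\le\delta^{-1-\kappa/2}$.
\end{proof}

\subsection{Two separated planes}
\begin{lemma}\label{lem:two}
The last sum $\Sigma$ in \eqref{eq:broad} satisfies
$\delta^{1/p}\|\Sigma\|_*\lesssim\delta^{1/(25p)}\|f\|_p$.
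\end{lemma}

\begin{proof}
For $F\ge0$ put
$$T_iF(P,t)=\tau^{-3}\int_{E_i}\int\int_{|Y-P+tX|\le\tau}
F(Y)\,dY\,d\nu_x(X)\,d\omega(x).$$
We have $2^{3n}\tau^3\le\delta^{-11\kappa}$ and
$2^n\delta^\kappa\tau\ge\delta^{-\kappa}$. Hence \eqref{eq:kernel} gives
\begin{equation}\label{eq:dom}
|u_i|\lesssim\delta^{-11\kappa}T_i|f|+\delta^{10}\,W*|f|.
\end{equation}
The kernel of $T_i$ has mass $O(1)$. It is $O(\delta^{-1/m}\tau^{-1})$,
because $\int_{A_j}\nu_x\,d\omega\le\delta^{-1/m}\mu$ and a ball of
radius $\tau$ has $\mu$-measure $O(\tau^2)$. By \eqref{eq:line}, the
kernel is supported where $|P-Y|\le4$ and
$|\zeta_i\cdot(P-Y)-t|\lesssim\tau$.

Let $B$ be a unit cube, and let $F$ be the restriction of $|f|^p$ to the
$4$-neighborhood of $B$. For a large $C$ put
$$F_i(s)=\int_{|\zeta_i\cdot Y-s|\le C\tau}F(Y)\,dY,
\qquad\text{so that}\quad\|F_i\|_1\lesssim\tau\|F\|_1.$$
For $P\in B$ and $|t'-t|\le\tau$ we have
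$T_iF(P,t)\lesssim\delta^{-1/m}\tau^{-1}F_i(\zeta_i\cdot P-t')$.
Averaging in $t'$ gives
$$\sup_tT_iF\cdot T_{i'}F\lesssim\delta^{-2/m}\tau^{-3}
\int_\R F_i(\zeta_i\cdot P-t')F_{i'}(\zeta_{i'}\cdot P-t')\,dt'.$$
The last integral is a function of $(\zeta_i-\zeta_{i'})\cdot P$ whose
$L^1(\R)$ norm is $O(\tau^2\|F\|_1^2)$. If
$|\zeta_i-\zeta_{i'}|\ge\delta^{1/6}$, then, since $m\ge3$,
$$\int_B\sup_tT_iF\cdot T_{i'}F\,dP\lesssim
\delta^{-2/m}\tau^{-1}\delta^{-1/6}\|F\|_1^2\le\delta^{-11/6}\|F\|_1^2.$$
On $B$ we have $(T_i|f|)^p\lesssim T_iF$ by H\"older's inequality. The
Cauchy--Schwarz inequality now yields
$$\int_B\sup_t\min\{T_i|f|,T_{i'}|f|\}^p\,dP
\lesssim\delta^{-11/12}\|F\|_1.$$
Sum over the cubes $B$, use \eqref{eq:dom}, and sum over the
$O(\delta^{-2\kappa})$ pairs. We get
$\|\Sigma\|_*\lesssim\delta^{-13\kappa-11/(12p)}\|f\|_p$, which is the
assertion.
\end{proof}

\subsection{One cluster of planes}
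If $\zeta_i\in q$ and $x\in E^q$, then \eqref{eq:V} shows that
$|\zeta_i\cdot\Gamma(x)-1|+|\zeta_i\cdot V(x)|\lesssim\delta^{1/6}$.
Hence $\omega(E^q)\le L_j$ for large $j$.

Let $f_x$ be functions with Fourier support in $\Omega_n$. Bound the
maximum over $q$ by the $\ell^p$ sum, and use Minkowski's inequality,
\eqref{eq:arc} and H\"older's inequality on each of the disjoint sets
$E^q$. This gives
\begin{equation}\label{eq:one}
\delta^{1/p}\Big\|\max_q\Big|\int_{E^q}(\nu_x)_t*f_x\,d\omega\Big|\Big\|_*
\lesssim2^{-\eta|n-j|}L_j^{1/p'}\Big(\int\|f_x\|_p^p\,d\omega\Big)^{1/p}.
\end{equation}

Split $Q_x=Q_x'+Q_x''$, where $Q_x'=Q_{x,n}^{2^{-n}}$. For $f_x=Q_x''f$
we keep \eqref{eq:one}. For $f_x=Q_x'f$ there is a second bound. By
\eqref{eq:kernel} and H\"older's inequality,
$|Q_x'f|^p\lesssim2^nW*|f|^p$ uniformly in $x$. Bounded translations
change $W$ only by a bounded factor, so the left side of \eqref{eq:one}
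is also $O(2^{(n-j)/p}L_j\|f\|_p)$. Take a geometric mean of the two
bounds, with a small weight on the second. The contribution of $Q_x'$ is
then
\begin{equation}\label{eq:flat}
\lesssim2^{-\eta|n-j|/2}L_j^{\,r}\|f\|_p
\qquad\text{for a fixed }r\in(1/p',1).
\end{equation}

\subsection{Summation}
In all these estimates, $f$ may be replaced by a smooth
Littlewood--Paley projection of $f$ whose multiplier equals $1$ on
$\Omega_n$. Rescale and take the $\ell^p$ sum over $k$, as in
\eqref{eq:global}. With $d=n-j$, Lemmas \ref{lem:u0} and \ref{lem:two},
\eqref{eq:one} and \eqref{eq:flat} give
\begin{equation}\label{eq:final}
\|\M_n[\mu_j]f\|_p\lesssim
\big(2^{-cj}+2^{-\eta|d|/2}L_j^{\,r}\big)\|f\|_p
+2^{-\eta|d|}L_j^{1/p'}B_{j,d}^{1/p},
\end{equation}
where
$$B_{j,d}=\int\sum_{l\in\Z}\|\Delta_{x,j,l}f\|_p^p\,d\omega(x),\qquad
\Delta_{x,j,l}=Q_{x,l}^{2^{-\kappa j}}-Q_{x,l}^{2^{-j-d}}.$$

Fix $d$ and $x$, and let $j\ge2|d|/\kappa$. The multiplier of
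$\Delta_{x,j,l}$ vanishes unless $\xi\in\Omega_l$ and
$2^{-2j}\le|\alpha_x(\xi)|\le2^{1-\kappa j}$. For each $\xi$, the sum of
$1/j$ over these pairs $(j,l)$ is $O(1)$. Hence
$\sum_{j,l}j^{-1}\|\Delta_{x,j,l}f\|_2^2\lesssim\|f\|_2^2$. The operators
are uniformly bounded on $L^\infty$. By interpolation and integration in
$x$,
$$\sum_jj^{-1}B_{j,d}\lesssim\|f\|_p^p.$$
Since $p'/p=1/(p-1)$, H\"older's inequality gives
$$\sum_jL_j^{1/p'}B_{j,d}^{1/p}\lesssim
\Big(\sum_jj^{1/(p-1)}L_j\Big)^{1/p'}\|f\|_p.$$
It also gives
$$\sum_jL_j^{\,r}\le\Big(\sum_jj^{1/(p-1)}L_j\Big)^r
\Big(\sum_jj^{-\frac r{(1-r)(p-1)}}\Big)^{1-r}<\infty,$$
because $r>1/p'$. Thus \eqref{eq:final} is summable over $j$ and
$|d|\le\kappa j/2$. \qed

\section{Proof of Theorem~\ref{thm:main} (iii)}

Let $p=m\ge3$ and $m'=m/(m-1)\le3/2$. Near $(0,0,1)$ the surface will be
\eqref{eq:graph} with
\begin{equation}\label{eq:example}
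\phi(x,y)=(y-g(x))^m+g(x),
\end{equation}
where $g$ is flat. This function is already in the form \eqref{eq:anc}.

\subsection{A flat staircase}
On $[0,1]$ let $T(u)=c\int_0^u\exp(-(v(1-v))^{-1/2})\,dv$, normalized by
$T(1)=1$. For all $A>0$, all affine functions $\ell$ and all $J\ge1$,
\begin{equation}\label{eq:T}
\big|\{u\in[0,1]:|AT-\ell|\le2^{-J}\max(A,\|\ell\|_\infty)\}\big|
\lesssim J^{-2}.
\end{equation}
To see this, let $J$ be large. If $\|\ell\|_\infty\ge CA$, then either
$AT-\ell$ or its derivative has size $\gtrsim\|\ell\|_\infty$ throughout,
and the claim is clear. Otherwise we may take $A=1$. Remove the points
within $CJ^{-2}$ of $0$ or $1$, and those within $2^{-J/4}$ of $1/2$. On
the two remaining intervals $|T''|\gtrsim2^{-3J/4}$, and
Lemma~\ref{lem:vdc} applies.

For $n\ge n_0$, with $n_0$ large, put
$$l_n=n^42^{-nm'},\qquad M_n=\lceil n^{-6}/l_n\rceil.$$
Place adjacent intervals $B_{n_0},B_{n_0+1},\dots$ of lengths
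$2M_nl_n\sim n^{-6}$ on the positive axis, from right to left, so that
they accumulate at $0$. Divide $B_n$ into $2M_n$ intervals of length
$l_n$, called alternately {\it risers} and {\it treads}. Let $g$ be the
continuous function with $g(0)=0$ such that on each of these intervals
$I=[x_I,x_I+l_n]$,
$$g(x)=g(x_I)+A_I\,T\Big(\frac{x-x_I}{l_n}\Big),\qquad
A_I=\begin{cases}2^{-n^2}&\text{on risers},\\
2^{-2^n}&\text{on treads}.\end{cases}$$
This is possible since $\sum_IA_I<\infty$. On $[-1,0]$ put $g(x)=T(-x)$.
For $k\ge1$ we have $|g^{(k)}|\lesssim_k2^{-n^2}l_n^{-k}$ on $B_n$, and
this tends to $0$ as $n\to\infty$. So $g$ is $C^\infty$ and flat at $0$.

\begin{lemma}\label{lem:stairs}
For large $J$ and all affine $\ell$,
$$|\{x:|g(x)-\ell(x)|\le2^{-J}\}|\lesssim J^{-m'}(\log J)^4.$$
\end{lemma}

\begin{proof}
The interval $[-1,0]$ contributes $O(J^{-2})$ by \eqref{eq:T}. The blocks
$B_n$ with $n^2\ge J/9$ have total length $O(J^{-5/2})$. In the other
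blocks, call $I$ exceptional if both $A_I$ and $\sup_I|\ell-g(x_I)|$ are
less than $2^{-J/2}$. By \eqref{eq:T}, the intervals that are not
exceptional contribute $O(J^{-2})$ in total.

An exceptional interval in $B_n$ is a tread, and it forces $2^n>J/2$ and
$|\ell'|\le2^{1-J/2}/l_n\le2^{1-J/2+\sqrt J}$. If $B_n$ contained two
exceptional intervals, their values $g(x_I)$ would differ by
$O(2^{-J/2+\sqrt J})$. But a riser lies between them, so these values
differ by at least $2^{-n^2}>2^{-J/9}$. Hence the exceptional intervals
have total length at most $\sum_{2^n>J/2}l_n\lesssim J^{-m'}(\log J)^4$.
\end{proof}

\subsection{The surface}
Choose a small rectangle $K=[-x_1,x_2]\times[-y_1,y_1]$ on which
$|\nabla\phi|\le1/10$ and $|g|\le y_1/2$, with $g''(-x_1)g''(x_2)\ne0$.
We have $\phi_{yy}\ne0$ where $y\ne g(x)$, and $\phi_{xx}=g''$ where
$y=g(x)$. So the Hessian matrix of $\phi$ is nonzero on $\partial K$.

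The graph of $1+\phi$ over a neighborhood of $K$ is a radial graph over a
part of the unit sphere. Extend it to a positive smooth radial graph over
the whole sphere. Such a surface is transversal. The vanishing of the
second fundamental form is a condition of codimension three on $2$-jets.
By Thom's transversality theorem, after a small perturbation away from
the graph over $K$, this form vanishes nowhere outside that graph. Let
$S$ be the resulting surface.

\subsection{The integrability condition}
Near a point where the second fundamental form is nonzero, the signed
distance to any plane has a first or second directional derivative that
is bounded below. Lemma~\ref{lem:vdc} and compactness show that the part
of $S$ outside the graph over $K$ contributes $O(\delta^{1/2})$ to
$D(\delta)$. On the graph over $K$, planes of slope at least $1/2$
contribute $O(\delta)$.

For the other planes, with $w=y-g(x)$,
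$$d_H\sim|w^m-bw+(1-b)(g(x)-\ell(x))|,$$
where $|b|\le1/2$ and $\ell$ is affine. For every $x$, the set of $w$
with $d_H\le\delta$ has measure $O(\delta^{1/m})$ by
Lemma~\ref{lem:vdc}. If $|g(x)-\ell(x)|\ge\delta^{1/(6m)}$, then
$|w|\gtrsim\delta^{1/(6m)}$ on this set. In that range the second
derivative in $w$ has size $\gtrsim\delta^{1/6}$, so the measure is
$O(\delta^{5/12})$. Since $5/12>1/m$, Lemma~\ref{lem:stairs} gives
\begin{equation}\label{eq:Dexample}
D(\delta)\lesssim\delta^{1/m}
\Big(\log\frac1\delta\Big)^{-m'}\Big(\log\log\frac1\delta\Big)^4
\end{equation}
for small $\delta$. Thus $(D_{m,\beta})$ holds whenever
$\beta<m'-1=1/(m-1)$.

\subsection{Unboundedness}
We take the function $|z|^{-1/m}$, which underlies the necessary
condition of \cite{IS96}, and cut it off to a narrow range of $y$. Let
$n$ be large, $J=2^n$ and $r=2^{-J/(4m)}$. Put
$$f(x,y,z)=|z|^{-1/m}\quad\text{if }|x|<2,\ |y|<3r,\ 2^{-J}<|z|<1,$$
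and $f=0$ elsewhere. Then $\|f\|_m^m\lesssim rJ$. Since $f$ is an
increasing limit of nonnegative $C_0^\infty$ functions, it may be used to
test $\M$.

Let $I_1,\dots,I_{M_n}$ be the treads in $B_n$, and let
$c_i=g(x_{I_i})\in[0,1]$. Then $0\le g-c_i\le2^{-J}$ on $I_i$, and the
$c_i$ are $2^{-n^2}$-separated. Since $r^{1/2}=o(2^{-n^2})$, the sets
$$O_i=\Big\{P:|P_1|\le1,\ r^{1/2}\le P_3\le1,\
\Big|P_2-\frac{c_iP_3}{1+c_i}\Big|\le r\Big\}$$
are pairwise disjoint.

For $P\in O_i$ choose $t=P_3/(1+c_i)$. Let $X\in S$ lie over
$(x,g(x)+w)$, where $x\in I_i$ and $r^2\le w\le r$. The first two
coordinates of $P-tX$ have absolute values less than $2$ and $3r$. The
third is $-t(w^m+g(x)-c_i)$. As $w^m\ge2^{-J/2}$, its absolute value lies
between $tw^m$ and $2tw^m$, and hence in $(2^{-J},1)$. Therefore
$$\M f(P)\gtrsim l_nP_3^{-1/m}\int_{r^2}^r\frac{dw}w
\sim l_nJP_3^{-1/m}.$$
Since $\int_{O_i}P_3^{-1}dP\sim rJ$, we conclude that
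$$\frac{\|\M f\|_m^m}{\|f\|_m^m}\gtrsim M_n(l_nJ)^m
\ge n^{-6}l_n^{m-1}2^{nm}=n^{4m-10}\longrightarrow\infty.$$
This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Some comments}

\subsection{Parallel tangent planes}
A single tread in Section~9 gives only the lower bound $l_nJ$, which
tends to $0$. The unboundedness comes from the $\ell^p$ sum over the
treads, whose planes are parallel but distinct. Sums of $p$-th powers
over translates of one body also occur in the necessary condition of
Buschenhenke, Ikromov and M\"uller \cite{BIM22}. That condition uses one
dyadic range of $t$, whereas our test function uses about $J$ of them.

\subsection{Remaining questions}
Theorem~\ref{thm:main} determines exactly which conditions
$(D_{p,\beta})$ are sufficient. It does not give a necessary and
sufficient condition for an individual surface, and for $(I_{p,\beta})$
it leaves the single value $\beta=1/(p-1)$ undecided. The estimate
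\eqref{eq:Dexample} also suggests the following finer question.

\begin{problem}
Let $p\ge3$ be an integer. Is $\M$ bounded on $L^p(\R^3)$ whenever
$D(\delta)\lesssim\delta^{1/p}(\log1/\delta)^{-p'}$ for small $\delta$?
\end{problem}

\end{document}
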